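\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,tikz}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\etalchar}[1]{$^{#1}$}
\let\epsilon=\varepsilon

\begin{document}

\title{Reconfiguring and Flattening All Polyhedra\\ with Finitely Many Creases}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a universal foldability theorem for surfaces. Consider any compact polyhedral surface in 3-space, of any genus and with or without boundary. The surface may be creased and its creases may move, but it may not stretch or touch itself. We show that any two piecewise linear isometric embeddings of the surface that are isotopic are joined by such a motion, with a bounded number of creases throughout. Thus polyhedral paper can be knotted, but it cannot lock. We also show that every polyhedral surface can be continuously flattened with finitely many creases, remaining embedded until the last moment. This answers a question posed by Demaine, Demaine, and Lubiw in 2001. Previously, finitely many creases were known to suffice for special classes, such as convex and semi-orthogonal polyhedra, while the only general construction used infinitely many.
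\end{abstract}

\section{Introduction}

A basic question about a foldable object is whether it can move between any two of its configurations without passing through itself. For a chain of line segments in the plane, the carpenter's rule theorem says that it can \cite{CDR03}. Connelly et al.\ \cite{CDD10} call this property \emph{universal foldability} and ask which hinged shapes have it. They prove it for open chains of slender planar shapes, and they construct locked chains of sharper triangles.

What happens one dimension higher, when planar shapes are hinged along whole edges to form a surface in space? If the hinges are fixed, universality fails badly. A convex polyhedron cannot move at all, and no closed polyhedron can change its volume \cite{CSW97}. The appropriate model is that of \emph{paper}: at each moment the surface consists of finitely many flat pieces, but the creases between them may slide. Demaine, Devadoss, Mitchell, and O'Rourke \cite{DDMO04} proved that paper in the shape of a simple polygon is universally foldable, in a model that permits self-touching. Their method rolls up the sheet, and it does not apply to closed surfaces.

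For general surfaces, even one special case has remained open. In 2001, Demaine, Demaine, and Lubiw asked whether every polyhedron can be continuously \emph{flattened}, that is, folded into a plane \cite[Open Problem 18.1]{DO07}. The answer is yes for convex polyhedra \cite{INV12,ADD14} and for semi-orthogonal polyhedra \cite{DDIN16}. Bern and Hayes \cite{BH11} showed that every orientable polyhedral surface has a flat folded state, but they give no motion and do not prescribe how the state is knotted. The most general result is due to Abel et al.\ \cite{ADD21}, who flatten every polyhedron using infinitely many creases that accumulate at the levels of the vertices. As they point out, this goes outside the standard model of folding.

We settle both questions with finitely many creases. Two embedded folded states of any polyhedral surface are joined by a folding motion if and only if they are isotopic (Theorem~\ref{thm:main}). Every polyhedral surface can be continuously flattened (Theorem~\ref{thm:flat}). Our motions never touch themselves, except in the final flat state.

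Both results rest on a correction theorem, which turns a nearly isometric motion into an exactly isometric one. The plan of first approximating by the method of Nash and Kuiper \cite{Nas54,Kui55}, and then folding each triangle of an acute triangulation, is due to Burago and Zalgaller \cite{BZ96}, who used it to construct a single embedding. For motions we need a different way to fold a triangle. It must grow continuously out of an unfolded face, work at every dihedral angle, and survive flattening. We use a perturbed triangle twist, a pattern familiar from origami tessellations \cite{LB11}. The metric error that it absorbs does not depend on how close the surface comes to touching itself. This allows us to apply it repeatedly, and so to carry a flat state from one metric to any other in finitely many steps.

\paragraph{Motivation.}
Constructions in origami and in the geometry of polyhedra often describe only a final state. Examples are Alexandrov's convex realization of a metric and the embeddings of Burago and Zalgaller. Our results show that, for an embedded final state, the existence of a folding process is a purely topological matter. Flattening itself models the packing of boxes and airbags \cite{ADD21}, for which finiteness of the crease pattern is a minimal requirement.

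\paragraph{Outline.}
Section~\ref{sec:paper} defines the model and collects our tools. Section~\ref{sec:correct} proves the correction theorem. Section~\ref{sec:lock} deduces universal foldability, and Section~\ref{sec:flat} treats flattening. Section~\ref{sec:conclusion} lists some remaining questions.

\section{Polyhedral Paper}
\label{sec:paper}

\subsection{States and Motions}

A \emph{piece of paper} $M$ is a compact connected surface, possibly with boundary and possibly nonorientable, glued from finitely many Euclidean triangles. We write $\theta(p)$ for the total angle at $p\in M$. A point is \emph{singular} if this angle differs from $2\pi$, or from $\pi$ on the boundary.

A \emph{state} is an injective map $M\to\R^3$ that is affine and isometric on each triangle of some finite triangulation. A \emph{folding motion} is a path of states, continuous in the uniform norm, in which the number of triangles is bounded.

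To describe flat states we use, for $0\le\tau\le1$, the seminorm
\[
|(x,y,z)|_\tau=\sqrt{x^2+y^2+\tau^2z^2}.
\]
A \emph{$\tau$-state} is defined like a state, with lengths measured by $|\cdot|_\tau$. For $\tau>0$, the map $D_\tau(x,y,z)=(x,y,\tau z)$ turns a $\tau$-state into a state. If $f$ is a $0$-state, then $D_0f$ is a flat folding of $M$, and the last coordinate of $f$ gives a noncrossing order of its layers. A \emph{flattening} is a continuous path $f_t$, $0\le t\le1$, with a bounded number of triangles, such that $f_t$ is a state for $t<1$ and $f_1$ is the projection of a $0$-state.

We often use the following criterion. A map that is affine on the simplices of a finite complex is injective if and only if simplices with no common vertex have disjoint images. (Given two points with the same image, subtract the common part of their barycentric coordinates.) In particular, injectivity survives small displacements of the vertices.

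\subsection{Three Known Theorems}

We abbreviate ``piecewise linear'' to PL.

\begin{theorem}[\cite{Bin57,Cra70,Sta77}]\label{thm:isotopy}
Every embedding $M\to\R^3$ is a uniform limit of PL embeddings, and all PL embeddings close enough to it are ambient isotopic to each other. Two ambient isotopic PL embeddings are joined by a path of embeddings that are linear on one fixed triangulation.
\end{theorem}

The \emph{type} of an embedding is the ambient isotopy class of the nearby PL embeddings. It is locally constant in the uniform norm.

\begin{theorem}\label{thm:acute}
\textup{(a) \cite{BZ60,Sar09}} Every triangulated piece of paper has a subdivision into acute triangles.

\textup{(b) \cite{Bis23}} There is an absolute constant $\theta_*>0$ such that every planar straight-line graph has a conforming triangulation with all angles in $[\theta_*,\pi/2-\theta_*/2]$, except that each interior angle of the graph smaller than $\theta_*$ is filled by an isosceles triangle with its apex there.
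\end{theorem}

The third tool is one corrugation step of the Nash--Kuiper construction. It is given by an explicit formula with one large frequency, so it applies to compact families. See also \cite[Chapter 21]{EM02}.

\begin{theorem}[\cite{Nas54,Kui55}]\label{thm:kuiper}
Let $T$ be a triangle. A compact family of smooth Riemannian metrics on $T$ can be written as a finite sum $\sum_j a_j^2\,d\ell_j^2$, with fixed linear functions $\ell_j$ and families of smooth functions $a_j$. Given compact families of smooth embeddings $g\colon T\to\R^3$ and of smooth functions $a$ supported in a compact part of the interior, there is an arbitrarily $C^0$-close family of embeddings, equal to $g$ off the support of $a$, whose induced metrics are arbitrarily close to $|dg|^2+a^2d\ell_j^2$.
\end{theorem}

\subsection{Cones}

Let $K$ be a triangulated surface. A \emph{cone} at $p\in K$ is an injective map from the tangent cone $T_pK$ to $\R^3$ that is linear on each of finitely many sectors. Its \emph{total angle} is the sum of the angles of the image sectors. A \emph{wedge} is a cone whose image consists of two half-planes, possibly coplanar.

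An embedding $g\colon K\to\R^3$ is \emph{regular} if it is smooth on each closed triangle and each differential $dg_p$ is a cone. Such maps are bi-Lipschitz. Similarly, a homeomorphism $\psi\colon K\to M$ is regular if it is smooth on each closed triangle, each $d\psi_p$ is bijective, and all singular points are images of vertices. In a family of regular maps, all derivatives are to depend continuously on the parameter.

For every $\gamma>0$ there is a smooth function $\chi\colon[0,\infty)\to[0,1]$ that equals $1$ near $0$, vanishes beyond $\gamma$, and satisfies $|r\chi'(r)|\le\gamma$. We call it a \emph{slow cutoff}. The next lemma is a standard use of such functions; compare \cite{BH22}.

\begin{lemma}\label{lem:cone}
Let $g_s$ be a compact family of regular embeddings and $v$ a vertex of $K$. Let $C_{s,\sigma}$, $0\le\sigma\le1$, be a continuous family of cones at $v$, linear on the sectors of $K$, with $C_{s,0}=(dg_s)_v$. Then $g_s$ can be changed in an arbitrarily small neighborhood of $v$ into a family of regular embeddings with cones $C_{s,1}$ at $v$. In that neighborhood, the new differential on each sector is arbitrarily close to some $C_{s,\sigma}$. The map $g_s$ is unchanged if $C_{s,\sigma}$ is independent of $\sigma$, and it remains PL near $v$ if it was so before.
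\end{lemma}

\begin{proof}
Replace $C_{s,\sigma}$ by its Bernstein polynomial of high degree in $\sigma$. This small change makes it smooth in $\sigma$ and preserves end values and constant homotopies. With $v$ as origin, put
\[
\tilde g_s(x)=g_s(x)-C_{s,0}(x)+C_{s,\chi(|x|)}(x).
\]
The derivative of $\chi$ contributes $O(\gamma)$ to the differential. On a small neighborhood $U$ of $v$, the Lipschitz constant of $g_s-C_{s,0}$ is much smaller than the lower Lipschitz bound of the cones. For $|y|\le|x|$ we have $|\chi(|x|)-\chi(|y|)|\,|y|\le\gamma(|x|-|y|)$. So on $U$ the difference $\tilde g_s(x)-\tilde g_s(y)$ equals $C_{s,\chi(|x|)}(x)-C_{s,\chi(|x|)}(y)$ up to a small multiple of the distance from $x$ to $y$. Hence $\tilde g_s$ is bi-Lipschitz on $U$. For small $\gamma$ the changed part also misses $g_s(K\setminus U)$.
\end{proof}

\section{Nearly Isometric Surfaces Can Be Folded Exactly}
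\label{sec:correct}

Given a slightly contracting embedding, we place a rigid piece of the paper at each vertex of a fine triangulation. The excess material goes into pleats between these pieces.

\subsection{Folding One Triangle}

A \emph{marked triangle} is an acute triangle $T=ABC$ with a direction and an interior point, the \emph{mark}, chosen on each side. We require that the perpendiculars to the sides at the marks bound a nondegenerate triangle $a_0b_0c_0$ in the interior of $T$. Here $a_0$ lies on the perpendiculars to $AB$ and $AC$, and so on. We scale $T$ to have diameter $1$ and place the origin inside it.

The \emph{data} for folding $T$ consist of three affine isometries $\varphi_A,\varphi_B,\varphi_C$ from the plane into $(\R^3,|\cdot|_\tau)$, and six rays $r_{XY}$, where $r_{XY}$ leaves the corner $X$ roughly toward the corner $Y$.

\begin{figure}[htbp]
\centering
\begin{tikzpicture}[scale=0.95]
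\coordinate (A) at (0,0); \coordinate (B) at (6,0); \coordinate (C) at (3,5.196);
\coordinate (a) at (3.196,1.046); \coordinate (b) at (3.496,2.245); \coordinate (c) at (2.308,1.905);
\coordinate (AB) at (3.196,0); \coordinate (BA) at (3.496,0);
\coordinate (BC) at (4.402,2.768); \coordinate (CB) at (4.252,3.028);
\coordinate (CA) at (1.402,2.428); \coordinate (AC) at (1.252,2.168);
\draw[fill=black!20] (AB)--(BA)--(b)--(a)--cycle (BC)--(CB)--(c)--(b)--cycle (CA)--(AC)--(a)--(c)--cycle;
\draw[thick] (A)--(B)--(C)--cycle;
\draw[dotted] (A)--(a) (B)--(b) (C)--(c) (AB)--(b) (BC)--(c) (CA)--(a);
\node[left] at (A) {$A$}; \node[right] at (B) {$B$}; \node[above] at (C) {$C$};
\node[below left] at (a) {$a$}; \node[right] at (b) {$b$}; \node[above] at (2.2,2.05) {$c$};
\node[below] at (2.85,0) {$P_{AB}$}; \node[below] at (3.9,0) {$P_{BA}$};
\end{tikzpicture}
\caption{The twist pattern: three cells, three pleats (shaded), and a central triangle.}
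\label{fig:twist}
\end{figure}

The pattern in Figure~\ref{fig:twist} has twelve vertices: the corners, a point $P_{XY}$ on each ray, and three points $a,b,c$. The \emph{cell} of $A$ is the quadrilateral $AP_{AB}aP_{AC}$, with diagonal $Aa$. The \emph{pleat} of the side $AB$ is the quadrilateral $P_{AB}P_{BA}ba$. If this side is directed from $A$ to $B$, we use the diagonal $P_{AB}b$, and we fix $P_{AB}$ at the same distance from $A$ as the mark. The other cells and pleats are defined likewise. Together with $abc$, this makes thirteen triangles.

Map the vertices of the cell of $X$ by $\varphi_X$, and extend affinely. The result is isometric on every triangle exactly when
\begin{equation}\label{eq:twist}
|\varphi_A(x)-\varphi_B(y)|_\tau^2-|x-y|^2=0
\quad\text{for }(x,y)=(P_{AB},P_{BA}),\ (P_{AB},b),\ (a,b),
\end{equation}
and likewise for the other two sides. These are nine equations in nine unknowns.

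\begin{lemma}\label{lem:twist}
For every compact family of marked triangles, the following holds for all sufficiently small $\epsilon>0$. Suppose that $0<\delta\le\epsilon$, that each $r_{XY}$ makes an angle at most $\epsilon\delta$ with $XY$, and that the $\varphi_X$ are isometries of the plane with
\[
|\varphi_X(x)-(x-\delta X)|\le\epsilon\delta\qquad(x\in T).
\]
Then \eqref{eq:twist} has a solution, continuous in the data, with these properties.
\begin{enumerate}[\upshape(a)]
\item The thirteen triangles are nondegenerate and tile a nonagon. The points $a,b,c$ are within $O(\epsilon)$ of $a_0,b_0,c_0$. The map moves points by $O(\delta)$ and reverses orientation exactly on the pleats.
\item If the three cells are lifted to distinct integer heights in $[-7,7]$, the resulting map to $\R^3$ is injective.
\item The solution extends continuously, and locally uniquely, to all nearby data in $\R^3$ and nearby $\tau$. The points $P_{AB},P_{BA}$ depend only on the mark, the direction, and the data along $r_{AB}$ and $r_{BA}$.
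\end{enumerate}
\end{lemma}

\begin{proof}
Write $P=P_{AB}$. The point $P^*=\varphi_B^{-1}\varphi_A(P)$ equals $P+\delta(B-A)+O(\epsilon\delta)$. Let $L_B$ be the perpendicular bisector of $PP^*$, and let $\rho$ be the reflection in $L_B$ followed by $\varphi_B$. Then $\varphi_A^{-1}\rho$ reverses orientation and fixes $P$, so it is the reflection in a line $L_A$ through $P$. The isometry $\rho$ agrees with $\varphi_A$ on $L_A$ and with $\varphi_B$ on $L_B$. Both lines are within $O(\epsilon)$ of the perpendicular at the mark. The angle between them is half the rotation angle of $\varphi_B^{-1}\varphi_A$, which is $O(\epsilon\delta)$. Near $T$ they therefore bound a strip of width $\frac12\delta|AB|\,(1+O(\epsilon))$.

Put $P_{BA}=L_B\cap r_{BA}$. Let $a$ be the intersection of $L_A$ with the corresponding line for $A$ on the side $AC$, and define $b,c$ likewise. The four vertices of the pleat are then mapped by $\rho$, so \eqref{eq:twist} holds.

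The triangle $a_0b_0c_0$ is a scaled copy of $ABC$ rotated through a right angle, so it has the same orientation. So do the triangles of the cells, which are close to convex quadrilaterals, and those of the pleats, which run across the strips. The boundary is a simple nonagon, so the triangles tile it. This proves (a).

For (b), let $\epsilon\to0$ and follow the images of the twelve vertices. In the limit, the cells and the central triangle become graphs over four polygons that tile $T$. If $m$ is the mark on $AB$ and $h_A,h_B$ are the heights, the pleat becomes the nondegenerate vertical trapezoid
\[
(m,h_A),\quad(m,h_B),\quad(b_0,h_B),\quad(a_0,h_A).
\]
It fills exactly the jump between the graphs on its two sides. Because $a_0b_0c_0$ is a rotated copy of $ABC$, the projections of the three trapezoids form a pinwheel: each ends at an interior point of another. Over its far endpoint a trapezoid has only one point, which is the vertex it shares with the other trapezoid. So the limiting map is injective. By compactness, so are the lifted maps for small $\epsilon$.

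For (c), we show that the Jacobian of \eqref{eq:twist} in the unknowns is invertible. With $x=P$, the left side is $|y-P^*|^2-|y-P|^2$, whose gradient is a nonzero normal to $L_B$. A vector in the kernel therefore fixes $P_{BA}$ on its ray and moves $b$ parallel to $L_B$. In the third equation, the gradient in $b$ is twice the difference between $a$ and its mirror image in $L_B$. The gradient in $a$ is twice the difference between $b$ and its mirror image in $L_A$, which is nonzero. So $a$ moves parallel to $L_A$. Using all three sides, each of $a,b,c$ moves parallel to two crossing lines, and the kernel is zero. The implicit function theorem now applies. The first equation alone determines $P_{BA}$.
\end{proof}

\subsection{The Correction Theorem}

A triangle is \emph{$\alpha$-acute} if its angles lie in $[\alpha,\pi/2-\alpha]$. When no face is vertical, a \emph{fold} is an edge whose two faces project to the same side of it in the horizontal plane. A cone is \emph{openable} if it is a wedge, or has a fold, or belongs to a boundary point.

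\begin{theorem}\label{thm:correct}
There is a function $\epsilon(\alpha)>0$ with the following property. Fix $\tau\in\{0,1\}$ and measure lengths and angles in $\R^3$ by $|\cdot|_\tau$. Let $\psi\colon K\to M$ be a regular homeomorphism, $\delta\colon K\to(0,1)$ a continuous function, and $g_s$, $0\le s\le1$, a family of regular embeddings. Assume:
\begin{enumerate}[\upshape(H1)]
\item At each vertex $v$, the cone $(dg_s)_v$ has total angle $\theta(\psi(v))$.
\item For each triangle $T$ there is an $\alpha>0$ such that, for every triangle $T'$ meeting $T$, every $x\in T'$, and every $s$, the triangle $(dg_s)_x(T')$ is $\alpha$-acute, $\theta(\psi(x))\le1/\alpha$, $\delta(x)\le\epsilon(\alpha)$, and
\[
\left|\frac{|(dg_s)_x\xi|_\tau}{|d\psi_x\xi|}-(1-\delta(x))\right|\le\epsilon(\alpha)\,\delta(x)\qquad\text{for all }\xi\ne0.
\]
\end{enumerate}
Then there is a path of $\tau$-states $f_s$ with a bounded number of triangles, arbitrarily close to $g_s\psi^{-1}$. For each vertex $v$ of $K$, the cone of $f_s$ at $\psi(v)$ is $(dg_s)_v$, reparametrized isometrically. Moreover:
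\begin{enumerate}[\upshape(a)]
\item Suppose that $\tau=1$, $K$ is a geodesic triangulation of $M$, $\psi$ is the identity, and $\delta$ is constant. If $g_s=(1-\delta)f$ for some $s$ and some state $f$ that is linear on $K$, then a folding motion joins $f_s$ to $f$.
\item Suppose that $\tau=0$ and all cones of $g_s$ are openable. Then so are those of $f_s$, and $f_s$ is the start of a path of $\tau'$-states, $0\le\tau'\le\tau_0$, with $\tau_0>0$ and a bounded number of triangles.
\end{enumerate}
\end{theorem}

The hypotheses do not involve dihedral angles or distances between different sheets. These affect only the number of creases.

\begin{proof}
We suppress $s$. Divide each triangle of $K$ into $N^2$ triangles by lines parallel to its sides, and call the new simplices \emph{fine}. For large $N$, the $\psi$-images of the fine vertices span a geodesic triangulation of $M$, whose shapes approach those given by $d\psi$. Let $t>0$ be a small number, to be fixed before $N$.

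\emph{Marks.}
Direct each fine edge $e$ arbitrarily, and put its mark at distance $\sigma_e|e|$ beyond its midpoint. Take $\sigma_e\in\{\sigma,2\sigma,3\sigma\}$, where $\sigma>0$ depends only on how acute the triangles of $K$ containing $e$ are. It is chosen so small that each central triangle stays within half the distance from the circumcenter to the boundary. By Carnot's theorem, three perpendiculars are concurrent exactly when a signed sum $\sum\pm\sigma_e|e|^2$ vanishes. Treat the edges in turn. When $e$ is the last edge of a triangle, at most one of its three choices makes this sum smaller than $\sigma|e|^2/2$ in absolute value. Since $e$ lies in at most two triangles, a good choice remains. Thus the marked triangles inside $T$ belong, up to similarity, to a compact family that depends only on the $\alpha$ in (H2).

\emph{Offsets.}
Give the vertices of $K$ the color $c_v=0$. The other fine vertices have degree at most $6$, so we can give them colors $c_v\in\{1,\dots,7\}$, distinct for neighbors. Put $u_v=0$ at vertices of $K$. At any other fine vertex, $dg_v$ is a wedge or a half-plane. Choose a local orientation there, let $n,n'$ be the corresponding Euclidean unit normals of the two halves (with $n'=n$ on the boundary), and put
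\[
u_v=c_v\,\frac{n+n'}{1+\langle n,n'\rangle}.
\]
Injectivity gives $n'\ne-n$. We have $\langle u_v,n\rangle=\langle u_v,n'\rangle=c_v$.

\emph{The map.}
At every fine vertex, $dg_v$ has total angle $\theta(\psi(v))$. This is (H1) at vertices of $K$ and is automatic elsewhere. So there is an isometric parametrization $F_v$ of this cone by $T_{\psi(v)}M$, oriented like $dg_v\,d\psi_v^{-1}$. We normalize it to agree with that map on the direction of one chosen fine edge, a boundary edge if there is one. Translate $F_v$ so that its apex is at $g(v)+tu_v/N$. For a fine edge $vw$, let $r_{vw}$ be the ray from $\psi(v)$ that $F_v$ sends in the direction $dg_v(w-v)$. Between consecutive rays, $F_v$ is an affine isometry. After developing a fine triangle in the plane, we therefore have data for folding it.

We let $f$ be the twist pattern on each fine triangle. By Lemma~\ref{lem:twist}(c), neighboring patterns share the path $A,P_{AB},P_{BA},B$ and agree on it. These paths are $C^1$-close to the fine edges, so the nonagons tile $M$. It remains to show that the patterns exist and that $f$ is injective.

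\emph{Reduction to linear models.}
The map $g$ is bi-Lipschitz, and each pattern lies within $O(1/N)$ of the $g$-image of its triangle. So two patterns can meet only if they lie in a patch of bounded combinatorial radius, independent of $N$. Magnify such patches by $N$. Any sequence of them with $N\to\infty$ has a subsequence whose data converge to a \emph{model}, in which $g$ and $\psi$ are replaced by $dg_p$ and $d\psi_p$ for some $p$ and $s$. There are finitely many combinatorial kinds of patch, including all the choices above, and for each kind $(p,s)$ ranges over a compact set. It therefore suffices to show that in the models the patterns exist and form an injective map for all $t$ in some interval $(0,t_0]$. We then fix such a $t$ and take $N$ large.

\emph{Existence in the models.}
In a model, $g$ is a simplicial embedding, and at $t=0$ each $F_v$ parametrizes the star of $g(v)$. Consider a fine triangle $\Delta=ABC$, and write $\epsilon=\epsilon(\alpha)$. Implied constants depend only on $\alpha$. The sides of $g(\Delta)$ are those of the intrinsic triangle multiplied by $1-\delta+O(\epsilon\delta)$. Each angle at $A$, $B$, or $C$ changes by $O(\epsilon\delta)$, and each corner has at most $\alpha^{-2}$ such angles. So the rays deviate from the sides by $O(\epsilon\delta)$. After identifying the plane of $g(\Delta)$ suitably with that of $\Delta$, we get $\varphi_X(x)=x-\delta X+O(\epsilon\delta)$. We define $\epsilon(\alpha)$ to be small enough for Lemma~\ref{lem:twist} to apply. The patterns then exist for small $t$. At $t=0$, the points $P_{XY}$ map to the interiors of the sides of $g(\Delta)$, and $a,b,c$ map to its interior.

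\emph{Injectivity in the models.}
Take two simplices with no common vertex, in the patterns of $\Delta$ and $\Delta'$. There are three cases, and each argument is uniform over the models.

\begin{enumerate}[{Case} 1:]
\item $\Delta=\Delta'$. The cell of $X$ lies at height $\pm tc_X$ over the plane of $g(\Delta)$. Divide heights by $t$ and let $t\to0$. The limit is injective by Lemma~\ref{lem:twist}(b), so the pattern is injective for small $t>0$.
\item $\Delta$ and $\Delta'$ share no edge. At $t=0$ the two images lie in $g(\Delta)$ and $g(\Delta')$, so they can meet only at a common corner. That corner would be a vertex of both simplices. So the images are disjoint at $t=0$, and hence for small $t$.
\item $\Delta$ and $\Delta'$ share the edge $AB$. Let $\Pi$ be the plane that contains $g(AB)$ and the direction $u_A-u_B$. If $AB$ lies on an edge of $K$, then $\Pi$ bisects the dihedral angle. Otherwise the two triangles are coplanar, and $\Pi$ is transverse to them because $c_A\ne c_B$. In both situations $\Pi$ separates them. The vertices $A,P_{AB},P_{BA},B$ map into $\Pi+tu_A$. For small $t$, the other vertices of the two patterns map strictly to opposite sides of this plane. The two images can therefore meet only in their faces on the common path, and those are disjoint by Case~1.
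\end{enumerate}

This proves the main assertion. The discrete choices do not depend on $s$, so $f_s$ is continuous in $s$ by Lemma~\ref{lem:twist}(c).

For (a), keep $N$ and all discrete choices, and apply the construction to $(1-\delta')f$ for $0<\delta'\le\delta$. Every patch is now itself a model. So the result is a state for all $t\in(0,t_0(\delta')]$, where $t_0(\delta')$ is locally bounded away from zero. First decrease $t$, and then let $\delta'$ and $t$ tend to zero within this range. The states converge uniformly to $f$.

For (b), the cones of $f$ at fine vertices are cones of $g$, and all its other vertices lie on the boundary folds of pleats. So they are openable. Now increase $\tau'$ from $0$. Wedges and half-planes keep their total angle. Every other $F_v$ has a fold or a boundary ray. Rotating that ray about the vertical axis changes the total angle at $\tau'=0$ at rate $\pm2$ or $\pm1$. By the implicit function theorem, a small rotation, continuous in $\tau'$, keeps the total angle equal to $\theta(\psi(v))$. The data thus vary continuously with $\tau'$. Lemma~\ref{lem:twist}(c) supplies the patterns, and injectivity persists for small $\tau'$.
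\end{proof}

\section{Polyhedral Paper Cannot Lock}
\label{sec:lock}

In this section $\tau=1$.

\begin{theorem}\label{thm:main}
Two states of a piece of paper are joined by a folding motion if and only if they are ambient isotopic.
\end{theorem}

We make an isotopy nearly isometric, first at the vertices, then along the edges, and then on the faces. Theorem~\ref{thm:correct} does the rest.

\subsection{Moving One Vertex}

The \emph{link} of a cone is the simple polygonal curve that it cuts from the unit sphere. If the cone is isometric, its link has length $\theta(v)$. Suppose that $v$ is an interior point with $\theta(v)<2\pi$, and fix an orientation near $v$. The link of an isometric cone then lies in an open hemisphere. The \emph{sign} of the cone records whether the smaller complementary disk is on the left or the right of the link. At other points no sign is defined.

\begin{lemma}\label{lem:link}
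Let $C_s$, $0\le s\le1$, be a path of cones at $v\in M$, linear on fixed sectors. Suppose that $C_0$ and $C_1$ are isometric and have the same sign, if it is defined. After subdividing the sectors, the path is homotopic through cones, with fixed ends, to a path of isometric cones.
\end{lemma}

\begin{proof}
Write $\theta=\theta(v)$, and call a spherical curve \emph{short} if its length is at most $\theta$. We first deform the path of links, through piecewise smooth simple curves, into a path of short curves. If the links are arcs, shrink each along itself toward its initial point. The two end links stay short while this is done, which gives the required homotopy with fixed ends.

Suppose that the links are closed. Each end link can be moved through short curves to a small round circle, as follows. Round off its corners and apply the curve shortening flow. By Grayson's theorem \cite{Gra89}, the curve stays simple and either shrinks to a point or subconverges smoothly to a great circle. In the first case, scale it down further and use a planar isotopy, at a small scale, to make it round. In the second case, either it was a great circle from the start or $\theta>2\pi$. So we can reach the great circle through short curves and then shrink it through parallels.

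We can arrange that the two small circles have their small disks on the same side. If $\theta<2\pi$, this follows from the hypothesis on signs, since short curves stay in open hemispheres. If $\theta\ge2\pi$, slide one circle across the sphere if necessary.

Now consider the extended path from one small circle, through the given links, to the other. Choose continuously a point $q$ in the disk on the opposite side of each curve, antipodal to the centers of the circles at the two ends. Apply the M\"obius contractions from $q$ toward $-q$. Eventually all curves are short, while the two end circles only shrink. This gives the homotopy.

Reparametrize the path of short curves to constant speed, which is at most $1$. In the whole homotopy, the tangent directions on any sufficiently small parameter interval lie within an angle bounded below $\pi$. The curves are thus locally graphs, uniformly, and all sufficiently fine inscribed polygons are simple. Inscribe polygons using one fine partition that includes the original rays. A cone is determined by such a polygon and by a positive scale factor on each ray, and the scale factors can be interpolated linearly. We have therefore reached a path of simple polygons whose $i$th side has length at most the $i$th sector angle $\ell_i$, with equality at both ends.

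Finally, let $b>0$ be less than a third of every side length that occurs. Divide the $i$th sector into one angle $b$, then $2m$ equal angles, then another angle $b$. On the $i$th side, slide the new vertices so that the first and last pieces have length $b$ and the others are equal. Raise every second middle vertex perpendicularly to the left until the middle pieces have length $(\ell_i-2b)/2m$. These zigzags have height $O(1/m)$ and stay away from the corners, so the polygons remain simple for large $m$. Nothing changes at $s=0,1$, and the final cones are isometric.
\end{proof}

\subsection{Nearly Isometric Motions}

A regular embedding is \emph{$\eta$-isometric} if its differential multiplies all lengths by factors in $[1-\eta,1+\eta]$. The point of the next lemma is that the triangulation does not depend on $\eta$.

\begin{lemma}\label{lem:approx}
Let $f_0,f_1$ be ambient isotopic states whose signs agree at every point. There is a triangulation $K$ of $M$ such that, for every $\eta>0$, they are joined by a path of $\eta$-isometric embeddings that are regular on $K$ and have isometric cones at its vertices.
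\end{lemma}

\begin{proof}
Take a path $g_s$ that is linear on a fixed triangulation (Theorem~\ref{thm:isotopy}), and scale it so that $\|dg_s\|\le1$. Let $\gamma>0$ be small. The constants in $O(\gamma)$ below are absolute. None of the three steps changes $g_0$ or $g_1$.

\emph{Vertices.}
Apply Lemma~\ref{lem:link} at each vertex, and let $K$ be a subdivision that contains the new rays. At the added vertices the cones are linear on half-planes, and Gram--Schmidt deforms them to isometric cones without further subdivision. Divide every cone $C$ in these homotopies by $\max(1,\|C\|)$, and apply Lemma~\ref{lem:cone}. Now all vertex cones are isometric and $\|dg_s\|\le1+\gamma$.

\emph{Edges.}
Fix an edge $e$. In each adjacent triangle use orthonormal coordinates $(x,y)$, with $y=0$ on $e$ and $y>0$ inside. Let $Y(x)$ be an inward vector field along $e$ that equals $\partial_y$ near the endpoints. With a slow cutoff $\chi$, the map
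\begin{equation}\label{eq:reparam}
(x,y)\mapsto(x,y)+y\chi(y)\,(Y(x)-\partial_y)
\end{equation}
is a diffeomorphism of the triangle that fixes its boundary. Precomposing $g$ with it replaces $g_y$ by $dg(Y)$ along $e$. Near $e$, the new differential is arbitrarily close to a convex combination of the old and new differentials along $e$.

Choose cutoff functions $\omega_0,\omega_1,\omega_2$ of $(s,x)$ that vanish near the boundary of $[0,1]\times e$. Let $\omega_0=1$ wherever $dg_s$ is not $\gamma$-isometric, and let $\omega_{j+1}=1$ near the support of $\omega_j$.

First use \eqref{eq:reparam} with $Y=(1-\omega_1+\lambda\omega_1)\partial_y$, where $\lambda>0$ is tiny. This keeps $\|dg\|\le1+O(\gamma)$ and makes $g_y$ as small as we like near the support of $\omega_0$.

Next, wind the edge into a helix. Extend $x$ to a thin tube around the middle part of $g(e)$, constant on normal disks. Let $e_1(x),e_2(x)$ be an orthonormal normal frame, and let $\beta$ be a cutoff on the normal disks that equals $1$ at their centers. Compose $g$ with
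\[
\Phi(p)=p+\frac{a\beta}{k}\,(e_1\cos kx+e_2\sin kx),
\qquad a=\omega_0\sqrt{(1+2\gamma)^2-|g_x(x,0)|^2}.
\]
For large $k$, this is a diffeomorphism of each normal disk, and so of $\R^3$. We have $d\Phi=I+a\beta\,\nu\otimes dx+O(1/k)$, where $\nu$ is a unit normal to $g(e)$. Where $a\ne0$, the new $g_y$ is still tiny, and the new $|g_x|^2$ is arbitrarily close to $|g_x|^2+a^2\beta^2$. So $\|dg\|\le1+O(\gamma)$ still holds, and now $|g_x|=1+O(\gamma)$ along all of $e$.

Last, use \eqref{eq:reparam} with $Y=(1-\omega_2)\partial_y+\omega_2Y_1$, where $dg(Y_1)$ is the inward unit vector orthogonal to $g_x$. By convexity the bound on $\|dg\|$ persists. The map is now $O(\gamma)$-isometric along $e$. Treat all edges in this way.

\emph{Faces.}
For a suitable constant $c$, the form $(1+c\gamma)(dx^2+dy^2)-|dg_s|^2$ is positive definite on each triangle $T$. It is $O(\gamma)$ near the boundary of $[0,1]\times T$. Write it as $\sum a_j^2d\ell_j^2$. Let $\omega$ be a cutoff that vanishes near this boundary and equals $1$ outside the region where the form is $O(\gamma)$. Apply Theorem~\ref{thm:kuiper} to each $\omega a_j$ in turn. The changes are $C^0$-small and supported inside $T$, so the whole surface stays embedded. The result is $O(\gamma)$-isometric.
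\end{proof}

\subsection{Proof of Universal Foldability}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
A folding motion preserves type, so the condition is necessary.

Conversely, suppose first that all signs of $f_0$ and $f_1$ agree. Take an acute subdivision of the triangulation in Lemma~\ref{lem:approx}. Choose $\alpha$ so that its triangles are $2\alpha$-acute and all total angles are at most $1/\alpha$. Put $\delta=\epsilon(\alpha)$. For small enough $\eta$, the path given by the lemma, scaled by $1-\delta$, satisfies (H2) with $\psi$ the identity. It satisfies (H1) because the cones at the added vertices are wedges or half-planes. Theorem~\ref{thm:correct} gives a folding motion, and part (a) joins its ends to $f_0$ and $f_1$.

It remains to show that a folding motion can change the sign of $f_0$ at one point $v$ and nowhere else. The cone at $v$ is a cone over a simple planar polygon. After subdivision, it can be deformed through cones to an isometric regular pyramid of the same sign. By Lemma~\ref{lem:link}, this can be done through isometric cones $C_s$. Apply Lemma~\ref{lem:cone} with $g_s=f_0$ and $C_{s,\sigma}=C_{s\sigma}$. For every $\eta$ we get a path of $\eta$-isometric embeddings starting at $f_0$, regular on a fixed triangulation, with the correct total angles. As above, Theorem~\ref{thm:correct} gives a folding motion from $f_0$ to a state that is a regular pyramid near $v$. The cones at the other singular points are unchanged.

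Now move a plane perpendicular to the axis of the pyramid a short distance down from the apex, and reflect the tip in this plane. The reflected tip lies inside the pyramid, so this is a folding motion. It reverses the sign at $v$. The new vertices have total angle $2\pi$ and carry no sign.
\end{proof}

By Alexander's theorem, PL embeddings of a sphere have just two types, which are mirror images. This gives the first part of the following corollary. The second part is immediate.

\begin{corollary}
Any state of a polyhedral sphere can be folded into any other state or into its mirror image. A state of a polygon with holes can be folded from the unfolded sheet if and only if it is ambient isotopic to that sheet.
\end{corollary}

\section{Every Polyhedron Can Be Flattened}
\label{sec:flat}

\begin{theorem}\label{thm:flat}
Every state of every piece of paper is the start of a flattening.
\end{theorem}

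By Theorem~\ref{thm:main}, we need only find a $0$-state of the given type that can be opened slightly. We first find one for a convenient metric, and then change the metric in small steps. Until the last proof, $\tau=0$.

\subsection{A Flat State for the Wrong Metric}

\begin{lemma}\label{lem:start}
Every type contains a PL embedding with no vertical face and at least one fold, in which each vertex is of one of two kinds:
\begin{enumerate}[\upshape(i)]
\item an interior vertex whose cone projects bijectively to the horizontal plane;
\item a vertex whose cone does not project onto the whole plane.
\end{enumerate}
\end{lemma}

\begin{proof}
If $M$ has boundary, it is a disk with bands. Lay the disk horizontally and lay the bands along a generic projection of their cores. Realize each half twist by one fold across the band, as in a folded ribbon. Add a pleat across a corner of the disk, to ensure that there is a fold. Vertices on the folds and on the boundary are of kind (ii), and the others are of kind (i).

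If $M$ is closed, smooth the surface and make its height a Morse function with distinct critical values. A neighborhood of each critical level component is a disk or a pair of pants, and we make it horizontal. Between critical levels, the level curves move by an isotopy. Replace it by finitely many steps, each moving one curve across a horizontal annulus. After polygonal approximation, the surface consists of horizontal domains and vertical annuli, joined along entire boundary circles. Push the middle circle of each vertical annulus slightly outward to a parallel polygon, which creates a fold. Along each circle, two graphs over one-sided neighborhoods of its projection now meet. Its vertices are of kind (i) if these are opposite sides, and of kind (ii) otherwise.
\end{proof}

Fix such an embedding. Let $\mu_0$ be the metric that $|\cdot|_0$ induces on $M$, and let $V$ be the set of vertices of kind (ii). All singular points of $\mu_0$ lie in $V$. Enlarge $V$ by many points on a fold and on every boundary component. After reparametrizing by an isotopy of $M$, the singular points of the given metric lie in $V$ as well.

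These two metrics are joined by a path of polyhedral metrics with singular points in $V$. Indeed, each has a geodesic triangulation with vertex set $V$, possibly with loops and multiple edges \cite{BS07}. Linear interpolation of edge lengths makes it equilateral. Any two triangulations with vertex set $V$ are related, up to isotopy, by edge flips \cite{Hat91}. In an equilateral metric a flip exchanges the diagonals of a rhombus, and we can then interpolate to the equilateral metric again.

Fix this path. Along it, the total angle at $v\in V$ is a multiple $\kappa$ of its value for $\mu_0$, where $\kappa$ ranges over a compact interval $I\subset(0,\infty)$. Call two metrics on the path \emph{$\eta$-close} if they are related by a $(1+\eta)$-bi-Lipschitz PL homeomorphism that fixes $V$ and is isotopic to the identity. For every $\eta>0$, a finite chain of $\eta$-close metrics leads from $\mu_0$ to the given metric.

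\subsection{Cones with Adjustable Angle}

At $v\in V$, describe the cone of our embedding by the rays through
\[
(\cos\phi(u),\ \sin\phi(u),\ \zeta(u)),
\]
where $u$ is the angular coordinate of $\mu_0$. Then $\phi'=\pm1$, and $\phi$ takes values in a real interval shorter than $2\pi$. The curve $(\phi,\zeta)$ is simple and bi-Lipschitz. Put $H=\phi+\beta\zeta$, where $\beta>0$ satisfies $\beta\max|\zeta|<\pi/\max I$. For each $\kappa\in I$, the curve
\[
u\mapsto(\cos\kappa\phi(u),\ \sin\kappa\phi(u),\ H(u))
\]
is simple. Indeed, at a double point the two values of $\phi$ differ by a multiple of $2\pi/\kappa$, and also by at most $2\beta\max|\zeta|$. So they are equal, and then so are the values of $\zeta$.

For a partition $\Pi$ of the parameter domain, let $C(\kappa,\Pi)$ be the cone spanned by the corresponding points of this curve. If $\Pi$ is fine and contains the original rays, this cone meets the unit cylinder in a curve whose height is Lipschitz-close to $H$. Hence there is a partition $\Pi_v$ such that, for all $\kappa\in I$ and all $\Pi,\Pi'\supset\Pi_v$:
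\begin{itemize}
\item $C(\kappa,\Pi)$ is injective, its sector angles are less than $\pi/2$, and its total angle is $\kappa$ times the original one;
\item linear interpolation of heights between $C(\kappa,\Pi)$ and $C(\kappa,\Pi')$ passes through cones.
\end{itemize}
We call these cones \emph{helical}. They are openable, since $\phi$ must turn back on a closed link. A $0$-state is \emph{good} if all its cones are openable and those at $V$ are helical.

The metric $\mu_0$ has a good $0$-state of the given type. To see this, deform the cones of our embedding by changing heights only. At vertices of kind (i), scale the heights to zero. At $v\in V$, scale $\zeta$ to $\beta\zeta$ and then pass through $\sigma\phi+\beta\zeta$, $0\le\sigma\le1$, taking $\Pi_v$ fine enough for these simple curves too. Realize the deformations by Lemma~\ref{lem:cone}, take an acute subdivision, scale by $1-\delta$ for a small constant $\delta$, and apply Theorem~\ref{thm:correct}.

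\subsection{Changing the Metric}

\begin{lemma}\label{lem:step}
There is an $\eta>0$, depending only on the path of metrics, with the following property. If $\mu$ and $\mu'$ are $\eta$-close and $\mu$ has a good $0$-state, then $\mu'$ has a good $0$-state of the same type. The new state can be opened as in Theorem~\ref{thm:correct}\textup{(b)}.
\end{lemma}

The given state may have very small angles between its creases, and $\eta$ must not depend on them. We confine the thin triangles to tiny neighborhoods of the vertices, where we make the metric error exactly zero.

\begin{proof}
Choose $\alpha_0<\theta_*/4$ so that all total angles along the path are at most $1/\alpha_0$. Put $\delta_0=\epsilon(\alpha_0)$. The constants in $O(\eta)$ below are absolute, and we take $\eta$ small in terms of $\alpha_0$ alone.

Let $f$ be the given state and $\psi_0\colon(M,\mu)\to(M,\mu')$ the given homeomorphism. Triangulate $M$ so that both are linear and the rays of the helical cones are edges. The projections of all edges, divided at their intersections, form a planar straight-line graph $\Gamma$. Let $W\supset V$ be the finite set of points of $M$ that project to vertices of $\Gamma$.

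\emph{Adjusting the total angles.}
At $v\in V$, the preimage of $\Gamma$ defines a partition $\Pi$ that refines the current one. Deform the cone to $C(\kappa,\Pi)$, and then change $\kappa$ to the value $\kappa'$ required by $\mu'$. We have $\kappa'/\kappa=1+O(\eta)$. On each sector, this change preserves length along the two bounding rays and multiplies the angle by $1+O(\eta)$. So it distorts all lengths by $1+O(\eta)$, however thin the sector is. Lemma~\ref{lem:cone} gives an embedding $g$ that is smooth on each closed cell of the preimage of $\Gamma$ and PL near $W$. It has the total angles of $\mu'$, its cones are openable, and it distorts $\mu$ by $1+O(\eta)$.

\emph{Removing the error near $W$.}
Near $p\in W$, use polar coordinates for the metric induced by $g$, and near $\psi_0(p)$ use polar coordinates for $\mu'$. The two total angles are equal. In these coordinates,
\[
\psi_0(r,u)=(r\,a(u),\ b(u)),\qquad b(0)=0,\qquad a-1,\ a',\ b'-1=O(\eta).
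\]
With a slow cutoff $\chi(r)$, replace $a$ by $a+\chi\cdot(1-a)$ and $b$ by $b+\chi\cdot(u-b)$. The new map $\psi_1$ is a homeomorphism, isotopic to $\psi_0$, that distorts the metric of $g$ by $1+O(\eta)$. It is an isometry on disjoint disks of some radius $r_0$ around the points of $W$, on which $g$ is PL.

\emph{Choosing $\delta$.}
Let $\alpha_1\le\alpha_0$ be less than a quarter of the smallest angle of $\Gamma$, and put $\delta_1=\min(\delta_0,\epsilon(\alpha_1))$. For small enough $r_1>0$, there is a smooth function $\delta(r)$ with
\[
\delta=\delta_1\ \text{ for } r\le r_1,\qquad
\delta=\delta_0\ \text{ for } r\ge r_0,\qquad
0\le r\delta'(r)\le\epsilon(\alpha_0)\,\delta(r).
\]
Use it on the disks, and put $\delta=\delta_0$ elsewhere. Let $\psi$ be $\psi_1$ preceded by the radial maps $r\mapsto r(1-\delta_0)/(1-\delta(r))$, and enlarge the target $(M,\mu')$ by the factor $1/(1-\delta_0)$. On the disks, $|dg\,\xi|_0/|d\psi\,\xi|$ lies between $1-\delta-r\delta'$ and $1-\delta$. Outside them it is $1-\delta_0+O(\eta)$. So the inequality in (H2) holds everywhere with $\alpha_0$, and its left side is zero for $r\le r_1$.

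\emph{Triangulating.}
Subdivide each edge of $\Gamma$ at a small distance $\rho$ from each endpoint. Apply Theorem~\ref{thm:acute}(b), and pull the result back to a triangulation $K$ of $M$. Both $g$ and $\psi$ are regular on $K$. For small $\eta$, the nonexceptional triangles remain $\alpha_0$-acute under $dg$. Thus (H2) holds with $\alpha_0$ for every triangle that meets no exceptional one.

An exceptional triangle is isosceles, with its apex in $W$ and legs of length at most $\rho$ along the preimage of $\Gamma$. For small $\rho$, its image under $g$ is again isosceles and is $\alpha_1$-acute. All angles of $K$ are bounded below independently of $\rho$, and hence so are the size ratios of triangles that meet. For small $\rho$, all triangles within two steps of an exceptional one therefore lie in the disks $r\le r_1$. So (H2) holds with $\alpha_1$ for the remaining triangles.

Theorem~\ref{thm:correct} now gives a good $0$-state of the enlarged surface, close to $g\psi^{-1}$ and hence of the same type as $f$. Scale it by $1-\delta_0$.
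\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:flat}]
Start with the good $0$-state of $\mu_0$ that has the type of the given state. Apply Lemma~\ref{lem:step} along a finite chain of $\eta$-close metrics. We obtain a $0$-state $f^0$ for the given metric, still of the same type, and a path of $\tau$-states $f^\tau$, $0\le\tau\le\tau_0$, with a bounded number of triangles. For $\tau>0$, the map $D_\tau f^\tau$ is a state of that type. By Theorem~\ref{thm:main}, fold the given state into $D_{\tau_0}f^{\tau_0}$. Then follow $D_\tau f^\tau$ as $\tau$ decreases to $0$.
\end{proof}

\section{Conclusion}
\label{sec:conclusion}

Our proofs use compactness at several points and give no explicit bound on the number of creases. It would be interesting to know whether a polyhedron with $n$ vertices can always be flattened with a number of creases polynomial in $n$, and whether such a motion can be computed efficiently.

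The creases in our motions may move anywhere on the surface. In the model with infinitely many creases, Abel et al.\ \cite{ADD21} confine the moving creases to an arbitrarily small area. We do not know whether this is possible with finitely many.

Finally, Theorem~\ref{thm:main} concerns embedded states. It would extend to self-touching states if every noncrossing folded state could be opened by a short motion into an embedded one. Theorem~\ref{thm:correct}(b) provides such a motion for the flat states constructed here, but we leave the general case open.

\end{document}
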